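\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ext}{\textstyle\bigwedge}

\begin{document}

\title[Traces in Symmetric Homology]{Traces in Symmetric Homology and
  the Homology of Matrix Lie Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

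\begin{abstract}
  In characteristic zero, the Pontryagin product makes the symmetric
  homology of an algebra a module over the free graded commutative
  algebra on its cyclic homology.  We construct a free model of this
  module for every augmented algebra.  The model has one explicit
  generating summand for each partition, and it is minimal for
  square-zero algebras.  The same construction for $N\times N$ matrices
  computes the homology of the Lie algebra $\fsl_N$ over a free
  associative algebra, in all degrees and for all $N$.  We deduce that
  the Loday--Quillen--Tsygan theorem computes $H_i(\gl_N(A))$ for
  $i\le 2N-d$ whenever $A$ is generated by $d$ elements.  The classical
  range is $i\le N$.
\end{abstract}

\maketitle

\section{Introduction}

This paper describes how symmetric homology is assembled from cyclic
homology over a field $k$ of characteristic zero, and draws from that
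description two theorems about matrix Lie algebras.  Let $A=k\oplus I$
be an augmented algebra.  By means of the Pontryagin product
of~\cite{A2}, the natural map from cyclic to symmetric homology extends
to an algebra map $\Sym(HC_*(I))\to HS_*(A)$, which in general is
neither injective nor surjective.  We show (Theorem~\ref{thm.model} and
Corollary~\ref{cor.HS}) that $HS_*(A)$ is the homology of a complex
\begin{equation}\label{eq.main}
  \Sym(HC_*(I))\otimes\bigoplus_{\lambda}
  \bS_{\lambda[1]*\lambda'[1]}(I).
\end{equation}
There is one summand, in degree $|\lambda|$, for each partition
$\lambda$; the notation is explained in \S\ref{sub.notation}.  When
$I^2=0$, no smaller free model exists.

The construction works for $N\times N$ matrices, with symmetric
homology as the case $N=1$.  Its Koszul dual form determines the
homology of $\fsl_N(k\langle x_1,\dots,x_d\rangle)$ for all $N$ and $d$
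(Theorem~\ref{thm.free}).  Apart from a tensor factor
$H_*(\fsl_N(k))$, this homology lies in the degrees $sN$, and for
$s\ge1$ it is nonzero exactly when $s(d-1)\ge N$.  Since every algebra
has a free resolution, there is a consequence for cyclic homology
itself.  Loday--Quillen~\cite{LQ} and Tsygan~\cite{T} identified
$H_*(\gl_\infty(A))$, for unital $A$, with the free graded commutative
algebra on $HC_{*-1}(A)$, and the map
\begin{equation}\label{eq.stab}
  H_i(\gl_N(A))\longrightarrow H_i(\gl_\infty(A))
\end{equation}
is known to be bijective for $i\le N$ (see \cite[\S10.3]{L}).  We prove
that if $A$ is generated by $d$ elements, then~\eqref{eq.stab} is
bijective for $i\le2N-d$ and surjective for $i=2N+1-d$
(Theorem~\ref{thm.stable}).  For $d\le N+1$, surjectivity can fail in
the next degree.

Symmetric homology arose from the work of Fiedorowicz and
Loday~\cite{FL,F} on crossed simplicial groups.  Ault and
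Fiedorowicz~\cite{AF,A1} based its computation on certain complexes
$Sym^{(p)}_*$, described the map $HC_i\to HS_i$ for $i\le1$, and asked
for generators and relations for $\bigoplus_pH_*(Sym^{(p)}_*)$.
Symmetric homology has since been identified with one-dimensional
representation homology in characteristic zero~\cite{BR2}, and with the
free $E_\infty$ algebra on an associative algebra more
generally~\cite{ACGMP,BR3}.  Berest and Ramadoss~\cite{BR1} proved that
cyclic homology generates the invariant part of representation homology
in the limit $N\to\infty$, and that this can fail for finite $N$.  Our
model gives the correction terms for every $N$.  Complete unstable
calculations of Lie algebra homology are known for
$k[t]$~\cite{GL} and $k[t]/(t^m)$~\cite{FGT}.  We know of none for a
free algebra on several generators, nor of a stable range of slope two
valid for all finitely generated algebras.

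Two ingredients are borrowed.  Vre\'cica and
\v{Z}ivaljevi\'c~\cite{VZ} observed that the faces of a square
chessboard complex are unions of paths and cycles, and that
$Sym_*^{(p)}$ is the part without cycles.  The homology calculation in
Lemma~\ref{lem.homology} is the multilinear form of Lascoux's
resolution~\cite{La} and of its extension to modules of
covariants~\cite{EW,SSW}; for $N=1$, see~\cite{FH,RR}.  What we add is
that, for every algebra and every $N$, adjoining the cycles amounts to
killing the traces coming from cyclic homology.  Our description of
$Sym^{(p)}_*$ is by generators and relations in the derived sense
(Corollary~\ref{cor.Sym}).  We do not obtain a closed formula for its
Betti numbers.

\subsection{Symmetric Homology}

The category $\Delta S$ has objects $[n]=\{0,\dots,n\}$, and a morphism
is a map of sets with a total order on each fiber.  A unital algebra
$A$ defines a functor $B^{sym}_*A\colon[n]\mapsto A^{\otimes(n+1)}$, on
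which a morphism acts by multiplying along its fibers.  One sets
\begin{equation}
  HS_*(A)=\Tor_*^{\Delta S}(\underline{k},B_*^{sym}A).
\end{equation}
The representation homology $HR_*(A,k^N)$ is the derived functor of the
coordinate ring of the scheme of algebra maps $A\to M_N(k)$; it may be
computed from any free differential graded resolution of
$A$~\cite{BKR}.  By \cite[Theorem~1.1]{BR2}, in characteristic zero
there is an isomorphism of graded algebras
\begin{equation}\label{eq.BR}
  HS_*(A)\cong HR_*(A,k),
\end{equation}
where the left side carries the Pontryagin product.

\section{Preliminaries}

\subsection{Notational Conventions}\label{sub.notation}
The field $k$ has characteristic zero throughout.
\begin{enumerate}
\item {\it Gradings:} Complexes are graded homologically and obey the
  Koszul sign rule.  The shift $W[1]$ raises degrees by one, and
  $\Sym(W)$ is the free graded commutative algebra on $W$.  A chain map
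  is {\it $r$-connected} if its cone has no homology in degrees $\le r$.
\item {\it Partitions:} $\lambda'$ is the transpose of $\lambda$, and
  $s(\lambda)$ is the side of the largest square in its diagram.  The
  partition $\lambda[N]$ is obtained by adding $N$ boxes to each of the
  first $s(\lambda)$ rows.  We put
  $r_s(\lambda)=\lambda_1+\dots+\lambda_s$.
\item {\it Representations:} $S^\lambda$ is the Specht module and
  $\bS_\lambda$ is the Schur functor.  For partitions $\mu,\nu$ of $n$,
  \begin{equation}
    \bS_{\mu*\nu}(W)=(S^\mu\otimes S^\nu\otimes
    W^{\otimes n})_{\Sigma_n}.
  \end{equation}
  This is a sum of Schur functors, whose multiplicities are Kronecker
  coefficients.
\item {\it Matrices:} We fix $N\ge1$ and write $U=k^N$ and $G=GL(U)$.
\item {\it Multilinear parts:} In a functor
  $X(W)=\bigoplus_nX_n\otimes_{\Sigma_n}W^{\otimes n}$, we call $n$ the
  {\it weight} and $X_n$ the {\it multilinear part}.  The same formula
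  defines $X(W)$ for graded $W$.  If the $X_n$ are complexes, then
  $H_*(X(W))$ has multilinear parts $H_*(X_n)$.
\end{enumerate}

\subsection{Representation Homology and Traces}

Let $A=k\oplus I$ be an augmented algebra, and let
$\ba=(a_1,\dots,a_m)\in I^{\otimes m}$.  We use the standard operators
\[
  t\ba=(-1)^{m-1}(a_m,a_1,\dots,a_{m-1}),\qquad
  b'\ba=\sum_{r=1}^{m-1}(-1)^{r-1}(a_1,\dots,a_ra_{r+1},\dots,a_m),
\]
together with $\mathcal N=1+t+\dots+t^{m-1}$ and the Hochschild boundary
$b$.  They satisfy $b'\mathcal N=\mathcal Nb$.  Connes' complex $C$ has
$I^{\otimes m}/(1-t)$ in degree $m-1$ and differential $b$; its homology
is $HC_*(I)$ \cite[\S2.1]{L}.  The class of $\ba$ in $C$ is written
$[\ba]$.

Let $\cR(I)$ be the free graded commutative algebra on symbols
$x_{ij}(\ba)$ of degree $m-1$, where $m\ge1$ and $1\le i,j\le N$, which
are linear in $\ba$.  Its differential is $\delta+\beta$, where
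\begin{equation}\label{eq.delta}
  \delta x_{ij}(\ba)=\sum_{r=1}^{m-1}(-1)^r\sum_{l=1}^N
  x_{il}(a_1,\dots,a_r)\,x_{lj}(a_{r+1},\dots,a_m),\qquad
  \beta x_{ij}(\ba)=x_{ij}(b'\ba).
\end{equation}
This is the coordinate ring of the $N$-dimensional representations of
the cobar-bar resolution of $A$.  Hence $H_*(\cR(I))=HR_*(A,k^N)$.  The
group $G$ acts by conjugation.  The {\it trace map} of~\cite{BKR} is
\begin{equation}\label{eq.tau}
  \tau\colon C\to\cR(I),\qquad \tau[\ba]=\sum_{i=1}^Nx_{ii}(\mathcal N\ba).
\end{equation}
We have $\beta\tau=\tau b$, and $\delta\tau=0$ (this also follows from
Lemma~\ref{lem.paths}).  Thus $\cR(I)$ is a differential graded module
over the {\it trace algebra} $\cT=\Sym(C)$, whose homology is
$\Sym(HC_*(I))$.

\subsection{Regular Pairs of Partitions}\label{sub.pairs}

Let $\mu,\nu$ be partitions of $n$, padded with zeros to length $n$.
Put
\begin{equation}\label{eq.yz}
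  y_j=N+j-\nu_j,\qquad z_i=\mu_i-i+1\qquad(1\le i,j\le n).
\end{equation}
These integers lie in the interval $[1-n,N+n]$.  Call $(\mu,\nu)$ {\it
regular} if they are all distinct.  In that case exactly $N$ integers
$t_1<\dots<t_N$ of the interval are left over.  Let $U_{\mu\nu}$ be the
irreducible $G$-module of highest weight $(1-t_1,\dots,N-t_N)$, and let
\begin{equation}
  \ell(\mu,\nu)=\#\{(i,j):y_j<z_i\}.
\end{equation}
The reflection $x\mapsto N+1-x$ shows that $(\nu,\mu)$ is then regular
as well, with the same $\ell$ and with $U_{\nu\mu}=U_{\mu\nu}^*$.  The
numbers~\eqref{eq.yz} add up to $n(N+1)$, so $\sum t_r=\sum r$, and
scalar matrices act trivially on $U_{\mu\nu}$.  Define a graded
$G$-module $L^N(I)$ by
\begin{equation}\label{eq.L}
  L^N_j(I)=\bigoplus_{\substack{(\mu,\nu)\ \mathrm{regular}\\
      \ell(\mu,\nu)=j}}U_{\mu\nu}\otimes\bS_{\mu*\nu}(I).
\end{equation}
The sum runs over all weights $n\ge0$.

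\begin{example}\label{exa.cores}
  Let $\nu=\mu'$.  Then $z_i-y_j+N$ is the hook length of $\mu$ at
  $(i,j)$ if this box belongs to $\mu$, and is negative otherwise.  So
  $(\mu,\mu')$ is regular exactly when $\mu$ is an $N$-core, and then
  $n-\ell(\mu,\mu')$ counts the hooks of length less than $N$.
\end{example}

\begin{lemma}\label{lem.invariant}
  The regular pairs with $U_{\mu\nu}$ trivial are the pairs
  $(\lambda[N],\lambda'[N])$, where $\lambda$ is any partition.  Such a
  pair has $\ell=|\lambda|$ and $n=|\lambda|+s(\lambda)N$.  If $N=1$,
  every regular pair has this form.
\end{lemma}
\begin{proof}
  The pair is regular with $U_{\mu\nu}$ trivial exactly when the
  numbers~\eqref{eq.yz} fill $[1-n,0]\cup[N+1,N+n]$.  Write
  $\mu=(\bar p\,|\,q)$ and $\nu=(\bar q\,|\,p)$ in Frobenius notation.
  The $z$'s are the numbers $\bar p_i+1$ and the elements of $[1-n,0]$
  other than the $-q_i$.  The $y$'s are the numbers $N-\bar q_i$ and the
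  elements of $[N+1,N+n]$ other than the $N+1+p_i$.  So the condition is
  that $\bar p_i=p_i+N$ and $\bar q_i=q_i+N$ for all $i$.  This says
  that $\mu=\lambda[N]$ and $\nu=\lambda'[N]$ with $\lambda=(p\,|\,q)$.

  Let $s=s(\lambda)$.  Each of the $s$ positive $z$'s exceeds each of
  the $s$ nonpositive $y$'s.  In addition, $N+1+p_i$ exceeds $p_i-(s-i)$
  positive $y$'s, and $-q_i$ is exceeded by $q_i-(s-i)$ nonpositive
  $z$'s.  Hence $\ell=s+\sum(p_i+q_i)=|\lambda|$.  The last assertion
  holds because scalars act trivially.
\end{proof}

\subsection{Kostant's Theorem}

Let $X=X_1\oplus X_2$ with $\dim X_1=\dim X_2=n$, and order a basis of
$X$ so that the basis of $X_1$ comes first.  We use two classical
facts.  The first is the dual Cauchy formula
\begin{equation}\label{eq.cauchy}
  \ext(X\otimes U)=\bigoplus_\gamma\bS_\gamma(X)\otimes\bS_{\gamma'}(U),
\end{equation}
where $\gamma$ has at most $2n$ rows and at most $N$ columns.  The
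second is Kostant's theorem~\cite{K} for the abelian Lie algebra
$\mathfrak n=\operatorname{Hom}(X_1,X_2)\subset\gl(X)$.  Put
$\rho=(n,n-1,\dots,1-n)$.  Then $H_j(\mathfrak n;\bS_\gamma(X))$ is the
multiplicity-free sum of those irreducible
$GL(X_1)\times GL(X_2)$-modules whose highest weight $\omega$ is such
that $\omega+\rho$ is a rearrangement of $\gamma+\rho$ with exactly $j$
inversions.

\section{Trace Structure within Symmetric Homology}

\subsection{The Complex of Paths and Cycles}

Adjoin to $\cR(I)$ a generator $c(\ba)$ of degree $m$ for each
$[\ba]\in C_{m-1}$, depending linearly on $[\ba]$.  We obtain the algebra
\begin{equation}
  \cP(I)=\cR(I)\otimes\Sym(C[1]),\qquad
  \partial x_{ij}(\ba)=\delta x_{ij}(\ba),\quad
  \partial c(\ba)=\tau[\ba].
\end{equation}
The derivation $\partial$ preserves weight and does not involve the
multiplication of $I$.  We regard the multilinear part $\cP_n$ as
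spanned by the monomials in which each of the letters $1,\dots,n$ occurs
once.

Let $E$ and $F$ have bases $e_1,\dots,e_n$ and $f_1,\dots,f_n$, and let
$u_1,\dots,u_N$ be the basis of $U$.  Let $\cK$ be the exterior algebra
on the elements
\[
  \theta_{ab}=e_a\otimes f_b,\qquad \psi_{al}=e_a\otimes u_l,\qquad
  \bar\psi_{al}=f_a\otimes u_l^*,
\]
graded by the number of $\theta$'s.  Give it the odd derivation
$\partial$ that kills $\psi_{al}$ and $\bar\psi_{al}$ and satisfies
\begin{equation}
  \partial\theta_{ab}=\sum_l\psi_{al}\bar\psi_{bl}.
\end{equation}
Then $\cK$ is a complex of $GL(E)\times GL(F)\times G$-modules.  Let
$\cK_n$ be the subcomplex spanned by the monomials that involve each
$e_a$ and each $f_a$ exactly once.  The group $\Sigma_n$ acts on it by
permuting both bases.

\begin{lemma}\label{lem.paths}
  There is a $\Sigma_n\times G$-equivariant isomorphism
  $\cP_n\cong\cK_n$ that preserves degrees and commutes with $\partial$.
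\end{lemma}
\begin{proof}
  For distinct letters $a_1,\dots,a_m$, send
  \begin{align}
    x_{ij}(a_1,\dots,a_m)&\longmapsto
    \bar\psi_{a_1i}\,\theta_{a_1a_2}\cdots\theta_{a_{m-1}a_m}\,
    \psi_{a_mj},\label{eq.path}\\
    c(a_1,\dots,a_m)&\longmapsto
    (-1)^m\,\theta_{a_ma_1}\theta_{a_1a_2}\cdots\theta_{a_{m-1}a_m}.
    \label{eq.cycle}
  \end{align}
  These assignments respect degrees and parities, and~\eqref{eq.cycle}
  respects the relation $c(t\ba)=c(\ba)$.  So they extend
  multiplicatively to an equivariant map $\cP_n\to\cK_n$.

  Given a monomial of $\cK_n$, draw an edge $a\to b$ for each factor
  $\theta_{ab}$.  Every vertex has at most one incoming and one outgoing
  edge, so the graph is a disjoint union of paths and cycles.  The
  remaining factors are one $\bar\psi$ at the start and one $\psi$ at
  the end of each path.  Hence our map is, up to signs, a bijection
  between monomial bases.

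  In~\eqref{eq.path}, the factor $\theta_{a_ra_{r+1}}$ is preceded by
  $r$ odd factors.  Applying $\partial$ to it therefore gives the $r$th
  term of $\delta$ in~\eqref{eq.delta}.  In~\eqref{eq.cycle}, apply
  $\partial$ to the first factor and move $\psi_{a_ml}$ to the right
  end, past $m$ odd factors.  The result is the image of
  $\sum_lx_{ll}(\ba)$.  By cyclic symmetry, the other factors contribute
  the images of $\sum_lx_{ll}(t^r\ba)$ for $0<r<m$.  The total is the
  image of $\tau[\ba]$.
\end{proof}

\begin{lemma}\label{lem.homology}
  As a $\Sigma_n\times G$-module,
  \begin{equation}
    H_j(\cP_n)\cong\bigoplus U_{\mu\nu}\otimes S^\mu\otimes S^\nu,
  \end{equation}
  summed over the regular pairs of partitions of $n$ with
  $\ell(\mu,\nu)=j$.  Consequently $H_*(\cP(I),\partial)\cong L^N(I)$.
\end{lemma}
\begin{proof}
  Let $\Phi=\ext(E\otimes U\oplus F\otimes U^*)$.  Then $\cK$ is the
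  Koszul complex of the commuting operators
  $\sum_l\psi_{al}\bar\psi_{bl}$ on $\Phi$.  Take $X_1=F^*$ and $X_2=E$,
  with ordered basis $f_n^*,\dots,f_1^*,e_1,\dots,e_n$.  Contraction
  with a top form on $F^*\otimes U$ gives an isomorphism
  \begin{equation}\label{eq.twist}
    \Phi\otimes(\det F^*)^{N}\otimes(\det U)^{n}\cong\ext(X\otimes U).
  \end{equation}
  It turns multiplication by $\bar\psi_{bl}$ into contraction against
  $f_b^*\otimes u_l$.  So $\sum_l\psi_{al}\bar\psi_{bl}$ becomes the
  action of the matrix unit $f_b^*\mapsto e_a$.  After the twist
  in~\eqref{eq.twist}, therefore, $\cK$ computes
  $H_*(\mathfrak n;\ext(X\otimes U))$.

  Let $\mu,\nu$ be partitions of $n$.  The module
  $\bS_\mu(E)\otimes\bS_\nu(F)\otimes(\det F^*)^N$ has highest weight
  $\omega=(N-\nu_n,\dots,N-\nu_1,\mu_1,\dots,\mu_n)$, and
  \[
    \omega+\rho=(y_n,\dots,y_1,z_1,\dots,z_n).
  \]
  As $\gamma$ ranges over the partitions in~\eqref{eq.cauchy}, the
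  entries of $\gamma+\rho$ range over all $2n$-element subsets of
  $[1-n,N+n]$.  By Kostant's theorem, $\bS_\mu(E)\otimes\bS_\nu(F)$
  occurs in $H_*(\cK)$ only if $(\mu,\nu)$ is regular.  It then occurs
  for exactly one $\gamma$, in degree $\ell(\mu,\nu)$, with multiplicity
  space $\bS_{\gamma'}(U)\otimes(\det U)^{-n}$.  The integers of the
  interval missing from $\gamma+\rho$ are $t_r=n+r-\gamma'_r$
  \cite[I.(1.7)]{M}.  So the multiplicity space is $U_{\mu\nu}$.

  Finally, $\cK_n$ is the space of weight $(1,\dots,1)$ for both $GL(E)$
  and $GL(F)$.  This weight space of $\bS_\mu(E)\otimes\bS_\nu(F)$ is
  $S^\mu\otimes S^\nu$ if $|\mu|=|\nu|=n$, and is zero otherwise.  Now
  apply Lemma~\ref{lem.paths}.
\end{proof}

\subsection{A Free Model over Cyclic Homology}

\begin{theorem}\label{thm.model}
  Let $A=k\oplus I$ be an augmented algebra, and let $N\ge1$.
  \begin{enumerate}
  \item[(a)] There is a differential $D$ making $\cT\otimes L^N(I)$ a
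    differential graded $\cT$-module, and a quasi-isomorphism of
    $\cT$-modules $\cT\otimes L^N(I)\to\cR(I)$.  Both are
    $G$-equivariant and natural in $I$.  On $L^N(I)$, the differential
    strictly lowers the weight of the second tensor factor.
  \item[(b)] There is a natural convergent spectral sequence
    \begin{equation}
      E^1=\Sym(HC_*(I))\otimes L^N(I)\Longrightarrow HR_*(A,k^N).
    \end{equation}
    Moreover, $HR_*(A,k^N)$ is the homology of a $G$-equivariant,
    $\Sym(HC_*(I))$-linear differential on $E^1$.
  \item[(c)] If $I^2=0$, then $D$ vanishes modulo the augmentation ideal
    of $\cT$, and
    \begin{equation}
      \Tor_*^{\cT}(k,\cR(I))\cong L^N(I).
    \end{equation}
  \end{enumerate}
\end{theorem}
\begin{proof}
  Let $\mathcal G=\cT\otimes\cP(I)$.  Give it the derivation $d$ that
  extends the differentials of $\cT$ and $\cR(I)$ and satisfies
  \begin{equation}
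    d\,c(\ba)=\tau[\ba]-[\ba]-c(b\ba).
  \end{equation}
  Since $\tau$ is a chain map, $d^2=0$.  Replace the generators $[\ba]$
  by $w(\ba)=[\ba]-\tau[\ba]$.  Then $dw(\ba)=w(b\ba)$ and
  $dc(\ba)=-w(\ba)-c(b\ba)$, so the $w$'s and $c$'s span an acyclic
  complex $Y$, and $\mathcal G=\cR(I)\otimes\Sym(Y)$.  Hence the algebra
  map $\mathcal G\to\cR(I)$ that kills $Y$ is a quasi-isomorphism.  It
  sends $[\ba]$ to $\tau[\ba]$, so it is $\cT$-linear.

  Write $d=d_0+d_1$, where $d_0=b\otimes1+1\otimes\partial$.  Then $d_1$
  is the $\cT$-linear derivation
  \[
    x_{ij}(\ba)\longmapsto x_{ij}(b'\ba),\qquad
    c(\ba)\longmapsto-[\ba]-c(b\ba).
  \]
  It strictly lowers the weight of the factor $\cP(I)$.  By complete
  reducibility, we may choose for each $n$ a
  $\Sigma_n\times G$-equivariant deformation retraction of $\cP_n$ onto
  its homology.  By Lemma~\ref{lem.homology}, these give a $\cT$-linear,
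  weight-preserving deformation retraction of $(\mathcal G,d_0)$ onto
  $\cT\otimes L^N(I)$, natural in $I$.  Call its inclusion, projection
  and homotopy $\iota$, $\pi$ and $h$.  The operator $hd_1$ is locally
  nilpotent, because it lowers weight.  With the signs of~\cite{Cr}, the
  homological perturbation lemma yields the differential
  \begin{equation}\label{eq.D}
    D=b\otimes1+\sum_{r\ge0}\pi d_1(hd_1)^r\iota
  \end{equation}
  and a quasi-isomorphism $\sum_r(hd_1)^r\iota$ from
  $\cT\otimes L^N(I)$ to $(\mathcal G,d)$.  This proves~(a).

  Filter by the weight of $L^N(I)$.  The filtration is exhaustive and
  bounded below, and it gives the spectral sequence in~(b).  Choose a
  chain map $C\to HC_*(I)$ inducing the identity on homology.  Base
  change along the resulting map $\cT\to\Sym(HC_*(I))$ is an isomorphism
  on $E^1$, hence a quasi-isomorphism.  This finishes~(b).

  If $I^2=0$, then $b=b'=0$.  So $d_1$ vanishes modulo the augmentation
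  ideal of $\cT$, and by~\eqref{eq.D} so does $D$.  The weight
  filtration shows that $\cT\otimes L^N(I)$ is a semifree $\cT$-module,
  so it computes $\Tor$.  This proves~(c).
\end{proof}

\begin{corollary}\label{cor.HS}
  For every augmented algebra $A=k\oplus I$, the symmetric homology
  $HS_*(A)$ is the homology of a $\Sym(HC_*(I))$-linear differential on
  the module~\eqref{eq.main}, with the summand indexed by $\lambda$ in
  degree $|\lambda|$.
\end{corollary}
\begin{proof}
  Take $N=1$, and use~\eqref{eq.BR} and Lemma~\ref{lem.invariant}.
\end{proof}

\begin{remark}
  An algebra $A$ without an augmentation is handled by taking $I=A$, so
  that $k\oplus I\cong k\times A$.  The idempotent $e=(0,1)$ is central,
  so $A$ is the homotopy pushout of
  $k\times A\leftarrow k[t]\to k[t^{\pm1}]$, where $t\mapsto e$
  \cite{BCL}.  Derived abelianization preserves homotopy pushouts and
  leaves $k[t]$ and $k[t^{\pm1}]$ unchanged.  Hence
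  $HS_*(A)=HS_*(k\times A)[e^{-1}]$.
\end{remark}

For $N=1$ and $I^2=0$, the multilinear part of $\cR(I)$ in weight $p+1$
is the complex $Sym_*^{(p)}$ of~\cite{AF}, up to the overall sign of the
differential.  The product of $\cR(I)$ is the product $\boxtimes$ of
that paper, and the trace of the word in $p+1$ letters is the
top-dimensional cycle $b_p$ defined there.  Since
Theorem~\ref{thm.model} is natural in $I$, we may take multilinear
parts.

\begin{corollary}\label{cor.Sym}
  Regard $k\oplus\bigoplus_pSym_*^{(p)}$ as a differential graded module
  over the free twisted commutative algebra on the symmetric group
  representations generated by the cycles $b_p$.  Its minimal free
  resolution has one representation of generators for each partition
  $\lambda$, namely $S^{\lambda[1]}\otimes S^{\lambda'[1]}$, in degree
  $|\lambda|$ and weight $|\lambda|+s(\lambda)$. \qed
\end{corollary}

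Free algebras give a statement in classical invariant theory.

\begin{corollary}\label{cor.procesi}
  Let $I$ be the augmentation ideal of
  $k\langle x_1,\dots,x_d\rangle$.  The ring of invariants
  $k[M_N(k)^d]^G$ has a free resolution over $\Sym(I/[I,I])$ whose $j$th
  term is
  \begin{equation}
    \Sym(I/[I,I])\otimes\bigoplus_{|\lambda|=j}
    \bS_{\lambda[N]*\lambda'[N]}(I).
  \end{equation}
\end{corollary}
\begin{proof}
  Here $HC_*(I)=I/[I,I]$ \cite[\S3.1]{L} and
  $HR_*(A,k^N)=k[M_N(k)^d]$, both concentrated in degree zero.  Take
  $G$-invariants in Theorem~\ref{thm.model}(b) and use
  Lemma~\ref{lem.invariant}.
\end{proof}

\begin{remark}
  The terms $j=0$ and $j=1$ say that traces generate the invariants, and
  that the relations are parametrized by $\Sym^{N+1}(I)$.  These are the
  theorems of Procesi~\cite{P} and Razmyslov~\cite{R}, and
  Corollary~\ref{cor.procesi} continues them to all higher syzygies.
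  The grading by $s(\lambda)$ has a numerical precedent in the
  expansions of Toeplitz determinants and unitary matrix integrals
  in~\cite{BO,Mu}.
\end{remark}

\section{Matrix Lie Algebras}

\subsection{Free Algebras}

For an algebra $B$, with or without unit, let $\fsl_N(B)$ be the kernel
of the trace $\gl_N(B)\to B/[B,B]$.  Let $T(V)$ be the tensor algebra on
$V$, let $J$ be its augmentation ideal, and put
$\fs=\fs_N=\fsl_N(J)$.  We allow $V$ to be graded.  In the next theorem
the subscript on $H_i$ is the exterior degree, and the total degree of a
class is $i$ plus its internal degree.

\begin{theorem}\label{thm.free}
  For every $N\ge1$, there is a $G$-equivariant isomorphism, natural in
  $V$,
  \begin{equation}\label{eq.free}
    H_i(\fs)\cong\bigoplus_{n\ge0}\
    \bigoplus_{\substack{(\mu,\nu)\ \mathrm{regular},\ |\mu|=|\nu|=n\\
        n-\ell(\mu,\nu)=i}}U_{\mu\nu}\otimes\bS_{\mu*\nu'}(V).
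  \end{equation}
  In particular, $H_i(\fs)^G=0$ unless $N$ divides $i$, and
  \begin{equation}\label{eq.freeinv}
    H_{sN}(\fs)^G\cong\bigoplus_{s(\lambda)=s}
    \bS_{\lambda[N]*(\lambda'[N])'}(V).
  \end{equation}
  Finally, $H_*(\fsl_N(T(V)))\cong H_*(\fsl_N(k))\otimes H_*(\fs)^G$.
\end{theorem}
\begin{proof}
  The Chevalley--Eilenberg complex of $\fs$ is a functor of $V$ of the
  kind described in \S\ref{sub.notation}(5).  So we may assume that $V$
  is finite dimensional and in degree zero.  Let $I$ be $V^*$ placed in
  degree $-1$.  In $\cP(I)$, the generators $x_{ij}(\ba)$ then have
  degree $-1$ and the generators $c(\ba)$ have degree $0$.  The Koszul
  rule changes the sign $(-1)^r$ in~\eqref{eq.delta} to
  $(-1)^{r(m-r)}$, and it cancels the sign in the operator $t$.  After
  we multiply the generators of weight $m$ by $(-1)^{\binom m2}$, the
  formulas read
  \[
    \partial x_{ij}(w)=\sum_{w=uv}\sum_lx_{il}(u)\,x_{lj}(v),\qquad
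    \partial c(w)=\sum_{\tilde w}\sum_ix_{ii}(\tilde w).
  \]
  Here $w,u,v$ are nonempty words in $V^*$, and $\tilde w$ runs over the
  $m$ rotations of $w$.

  The first formula identifies $(\cR(I),\delta)$ with the cochain
  complex $C^*(\gl_N(J))$, where duals are taken weight by weight.  The
  second shows that $\tau$ maps $C$ isomorphically onto the annihilator
  of $\fs$ in $\gl_N(J)^*$.  Thus $Y=C[1]\oplus\tau(C)$ is an acyclic
  subcomplex of the space of generators of $\cP(I)$, and the quotient by
  the ideal $(Y)$ is $C^*(\fs)$.  The filtration by powers of $(Y)$ is
  finite in each weight, and its associated graded complex is
  $\Sym(Y)\otimes C^*(\fs)$.  Hence $\cP(I)\to C^*(\fs)$ is a
  quasi-isomorphism.

  Now $I^{\otimes n}$ is $(V^*)^{\otimes n}$ twisted by the sign
  representation and placed in degree $-n$.  By
  Lemma~\ref{lem.homology}, a regular pair contributes
  $U_{\mu\nu}\otimes\bS_{\mu*\nu'}(V^*)$ to
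  $H^{n-\ell(\mu,\nu)}(\fs)$.  Dualize, and exchange $\mu$ and $\nu$,
  using $U_{\mu\nu}^*=U_{\nu\mu}$ and
  $\bS_{\mu*\nu'}\cong\bS_{\nu*\mu'}$.  This gives~\eqref{eq.free}, and
  Lemma~\ref{lem.invariant} gives~\eqref{eq.freeinv}.

  The last assertion is the Hochschild--Serre decomposition~\cite{HS}
  for $\fsl_N(T(V))=\fsl_N(k)\ltimes\fs$.  The invariants of $\fsl_N(k)$
  and of $G$ agree, since scalars act trivially.
\end{proof}

\begin{remark}
  If $V=k$, only the pairs $(\mu,\mu')$ contribute to~\eqref{eq.free}.
  By Example~\ref{exa.cores}, we obtain one irreducible representation
  for each $N$-core.  This is the theorem of Garland and
  Lepowsky~\cite{GL} for $t\,\fsl_N(k)[t]$.
\end{remark}

We next decide when~\eqref{eq.freeinv} is nonzero.  Let $W$ be ungraded
of dimension $d$.  The weight spaces of $\bS_{\mu*\kappa}(W)$ are the
coinvariants of $S^\mu\otimes S^\kappa$ under Young subgroups
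$\Sigma_{n_1}\times\dots\times\Sigma_{n_d}$.  Since Specht modules are
self-dual, we have the following criterion:
\begin{equation}\label{eq.criterion}
  \begin{gathered}
  \bS_{\mu*\kappa}(W)\neq0\text{ if and only if, for some partitions }
  \alpha^1,\dots,\alpha^d,\\
  \text{both $\bS_\mu$ and $\bS_\kappa$ occur in }
  \bS_{\alpha^1}\otimes\dots\otimes\bS_{\alpha^d}.
  \end{gathered}
\end{equation}

\begin{lemma}\label{lem.bound}
  Let $V=V_0\oplus V_+$, where $V_0$ has degree zero and dimension $d$,
  and $V_+$ lies in positive degrees.  Then $H_{sN}(\fs)^G$ vanishes in
  internal degrees less than $s(N-(d-1)s)$.
\end{lemma}
\begin{proof}
  Let $s(\lambda)=s$, and put $\mu=\lambda[N]$, $\nu=\lambda'[N]$ and
  $n=|\lambda|+sN$.  Fix a basis of $V_0$.  Consider the part of
  $\bS_{\mu*\nu'}(V)$ with $n_i$ factors equal to the $i$th basis vector
  and $m$ factors in $V_+$.  It lies in internal degrees $\ge m$, and it
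  is a quotient of
  \[
    (S^\mu\otimes S^{\nu'})_{\Sigma_{n_1}\times\dots\times\Sigma_{n_d}}
    \otimes V_+^{\otimes m}.
  \]
  Suppose it is nonzero.  Restrict to $\Sigma_{n-m}$ and
  use~\eqref{eq.criterion}.  We obtain partitions $\bar\mu\subset\mu$
  and $\bar\nu\subset\nu$ of $n-m$, and partitions
  $\alpha^1,\dots,\alpha^d$, such that $\bS_{\bar\mu}$ occurs in
  $\bigotimes_i\bS_{\alpha^i}$ and $\bS_{\bar\nu}$ occurs in
  $\bigotimes_i\bS_{(\alpha^i)'}$.  The highest weight of a constituent
  of a tensor product is dominated by the sum of the highest weights of
  the factors.  Therefore
  \begin{equation}\label{eq.dominance}
    r_s(\mu)\le m+\sum_ir_s(\alpha^i),\qquad
    r_s(\nu)\le m+\sum_ir_s((\alpha^i)').
  \end{equation}
  Every partition $\alpha$ satisfies
  $r_s(\alpha)+r_s(\alpha')\le|\alpha|+s^2$, with equality if
  $s(\alpha)=s$.  Adding the inequalities~\eqref{eq.dominance} gives
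  \[
    n+s^2+sN=r_s(\mu)+r_s(\nu)\le2m+(n-m)+ds^2.
  \]
  That is, $m\ge s(N-(d-1)s)$.
\end{proof}

\begin{corollary}\label{cor.nonzero}
  Let $V$ be ungraded of dimension $d\ge1$, and let $i>0$.  Then
  $H_i(\fs)^G$ is nonzero if and only if $i=sN$ with $s(d-1)\ge N$.  In
  that case it is infinite dimensional.
\end{corollary}
\begin{proof}
  The vanishing follows from Theorem~\ref{thm.free} and
  Lemma~\ref{lem.bound}.  Suppose that $s(d-1)\ge N$, and write
  $N=N_2+\dots+N_d$ with $0\le N_a\le s$.  Let $\lambda$ have exactly
  $s$ rows, with $\lambda_s\ge s$.  Then $\lambda[N]=\lambda+(N^s)$,
  while $(\lambda'[N])'$ is $\lambda$ with $N$ rows of length $s$
  appended.  Put $\alpha^1=\lambda$ and $\alpha^a=(s^{N_a})$ for
  $a\ge2$.

  The union of the rows of the $\alpha^a$ is $(\lambda'[N])'$, so this
  partition occurs in $\bigotimes_a\bS_{\alpha^a}$.  For $a\ge2$, the
  partition $(s^{N_a})$ dominates $(N_a^s)$.  Hence $(N^s)$ is a weight
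  of the $GL_s$-module $M=\bigotimes_{a\ge2}\bS_{\alpha^a}(k^s)$.  If
  the differences between consecutive rows of $\lambda$ are large
  enough, then $\bS_\lambda(k^s)\otimes M$ contains
  $\bS_{\lambda+\omega}(k^s)$ for every weight $\omega$ of $M$.  So
  $\lambda[N]$ occurs as well.  By~\eqref{eq.criterion}, infinitely many
  summands of~\eqref{eq.freeinv} are nonzero.
\end{proof}

\subsection{The Stable Range}

\begin{theorem}\label{thm.stable}
  Let $A$ be a unital associative $k$-algebra generated by $d\ge1$
  elements.  Then the map
  \[
    H_i(\gl_N(A))\longrightarrow H_i(\gl_\infty(A))\cong
    \Sym(HC_*(A)[1])_i
  \]
  is bijective for $i\le2N-d$ and surjective for $i=2N+1-d$.
\end{theorem}
\begin{proof}
  Put $r=2N+1-d$, so that $r\le2N$, and let $M>2N$.  It suffices to show
  that the map of Chevalley--Eilenberg complexes
  $C_*(\gl_N(A))\to C_*(\gl_M(A))$ is $r$-connected.  Choose a free
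  differential graded resolution $(T(V),d_V)\to A$, where
  $V=V_0\oplus V_+$ is as in Lemma~\ref{lem.bound}.  The functor
  $C_*(\gl_N(-))$ preserves quasi-isomorphisms, so we may replace $A$ by
  this resolution.  The cone of our map is then a first quadrant double
  complex, in which $d_V$ lowers the internal degree.  Filtering by
  internal degree, we see that it suffices to treat $T(V)$ with $d_V=0$.
  From now on, degrees are total degrees.

  Let $\mathfrak a=J/[J,J]$, an abelian Lie algebra in degrees $\ge0$.
  The trace gives an extension
  \begin{equation}
    0\longrightarrow\mathfrak k_N\longrightarrow\gl_N(T(V))
    \longrightarrow\mathfrak a\longrightarrow0,\qquad
    \mathfrak k_N=\gl_N(k)\ltimes\fs_N,
  \end{equation}
  and a compatible extension for $M$.

  By Lemma~\ref{lem.bound}, the summand of $H_*(\fs_N)^G$ with $s=1$
  lies in degrees at least $N+(N+1-d)=r$.  The summands with $s\ge2$ lie
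  in degrees at least $2N\ge r$.  The Hochschild--Serre spectral
  sequence for $\mathfrak k_N$ has
  $E^2=H_*(\gl_N(k))\otimes H_*(\fs_N)^G$.  So
  $H_i(\gl_N(k))\to H_i(\mathfrak k_N)$ is bijective for $i<r$.  For $M$
  in place of $N$, all summands with $s\ge1$ lie in degrees $\ge M>r$,
  so $H_i(\gl_M(k))\to H_i(\mathfrak k_M)$ is bijective for $i\le r$.
  The map $H_i(\gl_N(k))\to H_i(\gl_M(k))$ is bijective for $i\le2N$,
  since the first new exterior generator has degree $2N+1$.  Together,
  these three facts show that
  $C_*(\mathfrak k_N)\to C_*(\mathfrak k_M)$ is $r$-connected.

  Finally, filter $C_*(\gl_N(T(V)))$ by the number of factors lying
  outside $\mathfrak k_N$, and do the same for $M$.  These filtrations
  are finite in each degree.  The associated graded map is
  \[
    \Sym(\mathfrak a[1])\otimes C_*(\mathfrak k_N)\longrightarrow
    \Sym(\mathfrak a[1])\otimes C_*(\mathfrak k_M),
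  \]
  with zero differential on $\Sym(\mathfrak a[1])$.  This map is
  $r$-connected, and hence so is the original one.
\end{proof}

\begin{proposition}\label{prop.sharp}
  Let $1\le d\le N+1$, and let $A=k\oplus W$, where $\dim W=d$ and
  $W^2=0$.  Then~\eqref{eq.stab} is not surjective for $i=2N+2-d$.
\end{proposition}
\begin{proof}
  The part of $H_i(\gl_N(A))$ of weight $i$ in $W$ is the space of
  $G$-coinvariants of $\ext^i(U\otimes U^*\otimes W)$.  By Schur--Weyl
  duality, this is the sum of the finite dimensional spaces
  $\bS_{\lambda*\lambda'}(W)$ over the partitions $\lambda$ of $i$ with
  at most $N$ rows.  For $\gl_\infty(A)$, the sum runs over all
  partitions of $i$.

  Take $\lambda=(N+2-d,1^N)$, which has $N+1$ rows.  Both $\lambda$ and
  $\lambda'$ are obtained from $(N+2-d,1^{N+1-d})$ by adding $d-1$
  boxes.  So~\eqref{eq.criterion}, with $\alpha^2=\dots=\alpha^d=(1)$,
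  shows that $\bS_{\lambda*\lambda'}(W)\ne0$.  In weight $i$, therefore,
  the target of~\eqref{eq.stab} has larger dimension than the source.
\end{proof}

\subsection{Computed Results}

The first generating modules in Corollary~\ref{cor.HS} are
\begin{gather*}
  L^1_0(I)=k,\qquad L^1_1(I)=\Sym^2(I),\qquad
  L^1_2(I)=\bS_{21}(I)^{\oplus2},\\
  L^1_3(I)=\bS_{4}(I)\oplus\bS_{31}(I)\oplus\bS_{22}(I)\oplus
  \bS_{211}(I)^{\oplus3}.
\end{gather*}
Corollary~\ref{cor.Sym} can be checked against the Betti numbers listed
in~\cite{AF}.  Let $g_{n,s}$ be the dimension of the space of generators
of weight $n$ with $s(\lambda)=s$, and put $e_n=\sum_s(-1)^sg_{n,s}$.
The cycle $b_{m-1}$ generates a representation of dimension $(m-1)!$,
and $\exp(-\sum_m x^m/m)=1-x$.  Hence
\begin{equation}
  \sum_j(-1)^{n-j}\dim H_j(Sym_*^{(n-1)})=e_n-ne_{n-1}.
\end{equation}
In the table, the $g_{n,s}$ come from the hook length formula, and the
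last column is taken from~\cite{AF}.

\begin{center}
\begin{tabular}{c|r|r|r|l}
  $n$ & $g_{n,1}$ & $g_{n,2}$ & $e_n-ne_{n-1}$ &
  Signed Betti numbers of $Sym_*^{(n-1)}$\\
  \hline
  $2$ & $1$ & $0$ & $-1$ & $-1$\\
  $3$ & $4$ & $0$ & $-1$ & $-2+1$\\
  $4$ & $15$ & $0$ & $1$ & $-6+7$\\
  $5$ & $56$ & $0$ & $19$ & $-24+43$\\
  $6$ & $210$ & $25$ & $151$ & $-120+272-1$\\
  $7$ & $792$ & $588$ & $1091$ & $-720+1847-36$\\
  $8$ & $3003$ & $9212$ & $7841$ & $-5040+13710-829$\\
  \hline
\end{tabular}
\end{center}

\end{document}
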